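\documentclass[12pt,twoside]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{{\mathbb I}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\cqfd}{\hfill$\square$\par\medskip}

\begin{document}

\title{DiPerna-Lions flow for resonant particles and the Boltzmann-Maxwell system with plane or cylindrical symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}

We prove that the non-relativistic Boltzmann-Maxwell system with cut-off collisions, including hard spheres, has global renormalized solutions for arbitrarily large data with plane or cylindrical symmetry. The fields are only in $L^2$ and the particles can travel exactly as fast as the waves. The main step is a renormalization theorem, in any dimension, for finite sums of waves with no regularity across their fronts. We also show that uniqueness can fail for infinite sums, even if the waves share one H\"older profile and their amplitudes decay exponentially.

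\section{Introduction}

Global solutions with large data have been known since 1989 for the Boltzmann equation \cite{DL1} and for the Vlasov-Maxwell system \cite{DL2}. There is no comparable theory for the system which couples them,
\begin{equation}\label{vmb}
\begin{split}
&\partial_t f_\pm+v\cdot\nabla_xf_\pm\pm(E+v\times B)\cdot\nabla_vf_\pm=Q(f)_\pm,\qquad v\in\R^3,\\
&\partial_tE-\nabla\times B=-j,\qquad \partial_tB+\nabla\times E=0,\qquad j=\int v\,(f_+-f_-)\,dv .
\end{split}
\end{equation}
When the sign of the species is not written, we regard it as part of the velocity variable. Collisions do not change it, and $dv$, $dv_*$ include a sum over it. With this convention
\[
Q(f)=Q^+-Q^-=\int\!\!\int_{S^2} b\,(f'f'_*-ff_*)\,d\omega\,dv_*,
\]
where $f_*,f',f'_*$ are the values of $f$ at $v_*$, at $v'=v-((v-v_*)\cdot\omega)\,\omega$ and at $v'_*=v+v_*-v'$. The kernel $b$ is a function of $|v-v_*|$ and $|(v-v_*)\cdot\omega|$ with
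\begin{equation}\label{kernel}
0\le b\le C\,(1+|v-v_*|).
\end{equation}
Hard spheres correspond to $b=|(v-v_*)\cdot\omega|$.

Smooth solutions of \eqref{vmb} exist near a Maxwellian \cite{Gu}. For large data only measure-valued solutions have been constructed \cite{Li,AS2}; the stability results of \cite{HW} do not give existence. For kernels without cut-off there are solutions with a defect measure \cite{AS1}. The obstacle is a linear one. To pass to the limit in the collision term one has to renormalize the limiting transport equation. The theory of \cite{DL3,Bo,Am} requires a Sobolev or $BV$ force for this, while $(E,B)$ is only in $L^2$.

Jabin and Masmoudi \cite{JM} proposed to use Maxwell's equations in place of the missing derivative, and constructed the flow of relativistic particles in a vacuum field. Their argument needs the particles to be slower than the waves. This fails in \eqref{vmb}, where all velocities occur and particles keep crossing the resonance with the waves. Such resonances are a serious difficulty even without collisions and in one space dimension, see \cite{GPS}. In addition, the fields in \eqref{vmb} have a source which is barely integrable.

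The purpose of this paper is to handle resonances and rough sources, and to solve \eqref{vmb} in the following two geometries.
\begin{itemize}
\item {\em Plane symmetry}: the unknowns depend on one space variable, $x\in\Omega=\R$ or $\T$.
\item {\em Cylindrical symmetry}: $x\in\Omega=\R^2$, and $f(\mathsf Rx,\mathsf Rv)=f(x,v)$, $E(\mathsf Rx)=\mathsf RE(x)$, $B(\mathsf Rx)=\mathsf RB(x)$ for all rotations $\mathsf R$ about the third axis.
\end{itemize}
In both cases $v\in\R^3$ and all six components of the field are present. We call $(f,E,B)$ a {\em renormalized solution} if $f\geq0$, the quantity
\begin{equation}\label{bounds}
\int f\,(1+|x|^2+|v|^2+|\log f|)\,dx\,dv+\int(|E|^2+|B|^2)\,dx
\end{equation}
is locally bounded in time, $Q^\pm/(1+f)\in L^1_{loc}$, and Maxwell's equations and
\begin{equation}\label{renorm}
\partial_t\beta(f_\pm)+v\cdot\nabla_x\beta(f_\pm)\pm\dv_v\big((E+v\times B)\,\beta(f_\pm)\big)=\beta'(f_\pm)\,Q(f)_\pm
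\end{equation}
hold in the sense of distributions with their initial data. Here $\beta$ is any $C^1$ function on $[0,\infty)$ with $(1+s)\,\beta'(s)$ bounded. No defect measure is allowed in \eqref{renorm}. Put
\[
{\cal D}=\int\!\!\int_{S^2}b\,(f'f'_*-ff_*)\log\frac{f'f'_*}{ff_*}\,d\omega\,dv_*.
\]

\begin{theorem}\label{thvmb}
Assume \eqref{kernel}. Let $f^0\ge0$, $E^0$, $B^0$ have plane or cylindrical symmetry, with \eqref{bounds} finite. Then \eqref{vmb} has a global renormalized solution with these data and the same symmetry. It conserves the mass of each species locally and, for almost every $t$,
\[
\begin{split}
\int|v|^2f(t)+\int(|E|^2+|B|^2)(t)&\le\int|v|^2f^0+\int(|E^0|^2+|B^0|^2),\\
\int f\log f\,(t)+\frac14\int_0^t\!\!\int{\cal D}&\le\int f^0\log f^0 .
\end{split}
\]
\end{theorem}

In particular $\dv B$ and $\dv E-\int(f_+-f_-)\,dv$ do not depend on time, so the constraints are propagated. On $\T$, the choice $f^0_-=0$ gives the one species model with a neutralizing background. To our knowledge these are the first renormalized solutions for large data of the cut-off system with electromagnetic waves. We do not treat data without symmetry.

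Theorem \ref{thvmb} rests on a linear result which needs no symmetry. Let $O\subset\R^n$ be open and let $\alpha:\R^d\to\R^n$ be smooth with surjective differential, for instance $\alpha(v)=v$. Consider
\begin{equation}\label{kinetic}
{\cal L}g:=\partial_tg+\alpha(v)\cdot\nabla_xg+\dv_v(F\,g)=S,\qquad g(0)=g^0,
\end{equation}
for $x\in O$, $v\in\R^d$. Write $y=(t,x)$, and $(\curl\lambda)_{ab}=\partial_{y_a}\lambda_b-\partial_{y_b}\lambda_a$. We call $u\in L^2_{loc}(\R\times O)$ a {\em wave} if
\begin{equation}\label{wave}
\curl(u\,\lambda)\in L^1_{loc}\quad\mbox{for some smooth }\lambda:\R\times O\to\R^{1+n}\setminus\{0\}.
\end{equation}
This says that the derivatives of $u$ tangent to the hyperplanes $\lambda^\perp$ are in $L^1_{loc}$. Nothing is required of the remaining derivative. For $n=1$, every $L^2_{loc}$ solution of $\partial_tu+c\,\partial_xu\in L^1_{loc}$ with $c$ smooth is a wave. We take
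\begin{equation}\label{force}
F(y,v)=\sum_{j=1}^p a_j(y,v)\,u_j(y),\qquad a_j\in C^\infty,\quad\dv_va_j=0,
\end{equation}
where each $u_j$ is a wave with its own $\lambda_j$.

\begin{theorem}\label{thlin}
Let $F$ be given by \eqref{force}. If $g\in L^\infty_{loc}([0,\infty)\times O\times\R^d)$ solves \eqref{kinetic} with $S\in L^1_{loc}$ and $g^0\in L^\infty_{loc}$, then for every $\beta\in C^1(\R)$
\[
{\cal L}\beta(g)=\beta'(g)\,S,\qquad \beta(g)(0)=\beta(g^0).
\]
In particular, if $O=\R^n$, $\alpha$ is Lipschitz and $F$ is bounded, bounded solutions of \eqref{kinetic} are unique.
\end{theorem}

Uniqueness gives a unique DiPerna-Lions flow in the usual way \cite{AC}. No condition relates the speeds of the waves to each other or to those of the particles. By comparison, the result of \cite{CJ} for kinetic equations asks for $3/4$ of a derivative in every space direction. Those of \cite{BD,Ha} need no derivative, but concern autonomous problems with one degree of freedom and use the conservation of energy. The results on partially regular fields in \cite{LL,Le} use a triangular structure, and the uniqueness theorem of \cite{Br} for discontinuous equations assumes transversality.

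The $j$-th wave is resonant where $r_j=\lambda_j\cdot(1,\alpha(v))$ vanishes. Elsewhere its action on a particle can be integrated in time, at the cost of a factor $1/r_j$. This idea comes from \cite{GS}, see also \cite{BGP,JM}. We insert a regularization of $1/r_j$ into a logarithmic functional of the type introduced in \cite{CD}. One term in the resulting estimate is not small, but it has the wrong sign only while a particle {\em approaches} a resonance. Just after two trajectories have separated, they can only be {\em leaving} one, and this is enough to exclude the separation.

That argument requires finitely many waves. It is stated in \cite[Theorem 1.2]{JM} that, for $n=1$, uniqueness also holds for $F=\sum_l\mu_lF^0(x-\xi_lt)$ with $F^0$ bounded, arbitrary speeds, and $\sum_l l^\gamma\mu_l<\infty$ for some $\gamma>2$. We refer here to the preprint version. This statement is false.

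\begin{theorem}\label{thcounter}
Let $n=d=1$, $\alpha(v)=v$ and $0<s<1/2$. There are a bounded $F^0\in C^s(\R)$ and speeds $\xi_l\downarrow0$ such that, for
\begin{equation}\label{infinite}
F(t,x)=\sum_{l\ge1}2^{-l}\,F^0(x-\xi_l\,t),
\end{equation}
the equation ${\cal L}g=0$ has two distinct nonnegative solutions in $L^\infty(\R_+,L^1\cap L^\infty(\R^2))$ with the same initial value.
\end{theorem}

The gap in \cite{JM} is that the logarithmic functional used there is normalized by a length which is only a negative power of $|\log\delta|$. A bound of order $|\log\delta|^{3/4}$ on it then gives no smallness. This does not concern the main theorem of \cite{JM}. Theorem \ref{thcounter} shows that in Theorem \ref{thlin} one can neither allow infinite sums nor replace the hyperplanes by subspaces of codimension two.

\section{Proof of Theorem \ref{thlin}}

\subsection{Reduction of the problem}

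The renormalization property is local. Replacing $g$ by $\chi\,(g+C)$ for a cut-off $\chi$, we may assume that $g\ge0$ and that $g$ and $S$ have compact support. By adding a velocity variable on which nothing depends, we may assume that $d\ge2$. Then $a_j=\dv_vA_j$ for a smooth antisymmetric matrix $A_j$, and we cut off $A_j$ and $u_j$ away from the support of $\chi$.

Hence there are an open set ${\cal O}\Subset\R\times O$ and an open ball ${\cal B}\subset\R^d$ such that the $u_j$ are compactly supported in ${\cal O}$ and the $a_j$ in ${\cal K}={\cal O}\times{\cal B}$. Put $z=(x,v)$, $\bar\alpha=(1,\alpha)$ and $r_j(y,v)=\lambda_j(y)\cdot\bar\alpha(v)$. Where $r_j=0$, the spatial part of $\lambda_j$ is not zero, so that $\nabla_vr_j\ne0$. By compactness, for $0<\eps<1/2$,
\begin{equation}\label{log}
\sup_{y\in{\cal O}}\int_{\cal B}\frac{dv}{\eps+|r_j(y,v)|}\le C\,|\log\eps| .
\end{equation}

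Fix Borel representatives of the $u_j$. A {\em regular random trajectory} on a compact interval $I$ is a measurable family of absolutely continuous curves $Z=(X,V)$, indexed by a space with a finite measure $\pi$, such that
\[
\dot X=\alpha(V),\qquad\dot V=F(t,Z),
\]
and the law of $Z(t)$ is at most $C\,dz$ for all $t\in I$. The core of the proof is the following statement.

\begin{prop}\label{nobranch}
Let $Z,Z'$ be regular random trajectories on the same interval and the same measure space. Almost surely, if they agree at one time then they agree at all times.
\end{prop}

The assumptions are invariant under time reversal. It is therefore enough to show that $\pi({\cal S})=0$, where ${\cal S}$ is the event that for some $t_0$ one has $Z(t_0)=Z'(t_0)$ and $Z\ne Z'$ just after $t_0$. On ${\cal S}$ we have $(t_0,Z(t_0))\in{\cal K}$, as the motion is free outside the supports of the $a_j$.

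\subsection{Proof of Proposition \ref{nobranch}: First steps}

We use two parameters $\eta,\eps\in(0,1/2)$, and $\eps$ will tend to $0$ along a sequence with $\eta$ fixed. Constants $C$ depend on neither of them.

\subsubsection{Decomposition of the waves}

\begin{lemma}\label{decomp}
One can write $u_j=\bar u_j+w_j$ and $w_j\lambda_j=\nabla_yU_j+H_j$, with $\bar u_j$ smooth and $U_j\in H^1_{loc}$, in such a way that $|w_j|+|H_j|\le m$ and
\[
\begin{split}
|U_j(y)-U_j(y')|&\le C\,|x-x'|\,(m(y)+m(y')),\\
|H_j(y)-H_j(y')|&\le C\,(\eps^2+|x-x'|)\,(h_\eps(y)+h_\eps(y'))
\end{split}
\]
for $y=(t,x)$, $y'=(t,x')$ outside a null set. Here
\[
\|m\|_{L^2}\le C\,\eta,\qquad\|h_\eps\|_{L^1({\cal O})}\le C\,\eta\,|\log\eps|,
\]
and only $h_\eps$ depends on $\eps$.
\end{lemma}

\noindent{\bf Proof.} Let $\bar u_j$ be a mollification of $u_j$ supported in ${\cal O}$. By Friedrichs' lemma we can ensure that $\|w_j\|_{L^2}+\|\curl(w_j\lambda_j)\|_{L^1}\le\eta$. With $\Gamma$ the fundamental solution of the Laplacian on $\R^{1+n}$, put
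\[
U_j=\sum_a\partial_a\Gamma*(w_j\lambda_{j,a}),\qquad H_{j,b}=\sum_a\partial_a\Gamma*\curl(w_j\lambda_j)_{ab}.
\]
Then $w_j\lambda_j=\nabla U_j+H_j$, and both terms have $L^2$ norm at most $C\eta$. The bound on $U_j$ is the usual pointwise inequality for Sobolev functions, with $m=\sum_j(|w_j|+|H_j|+M|\nabla U_j|)$ and $M$ the maximal operator in $x$.

For $H_j$ we argue in the spirit of \cite{Ja,BC}. As $\nabla\Gamma$ is homogeneous of degree $-n$, we have for $\rho=|y-y'|$
\[
|\nabla\Gamma(y)-\nabla\Gamma(y')|\le\frac{C\,\rho}{|y|^n(\rho+|y|)}+\frac{C\,\rho}{|y'|^n(\rho+|y'|)}.
\]
Since $\rho/(\rho+|y|)\le(\eps^2+\rho)/(\eps^2+|y|)$, we may take for $h_\eps$ the convolution of $\sum_j|\curl(w_j\lambda_j)|$ with $|y|^{-n}(\eps^2+|y|)^{-1}$.\cqfd

\subsubsection{Definition of the functional}

From now on functions are evaluated at $(t,Z(t))$, and primed functions at $(t,Z'(t))$. We write $\delta\phi=\phi'-\phi$ and $\hat\phi=\phi+\phi'$.

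Almost every trajectory spends no time in a given null set, and a given locally integrable function is integrable along it. Moreover, mollifications of $U_j$ converge along almost every trajectory in $W^{1,1}(I)$, up to a subsequence. Thus $\delta U_j$ has an absolutely continuous representative, which vanishes whenever $X=X'$, and while both curves are in ${\cal K}$
\begin{equation}\label{dU}
\frac d{dt}\delta U_j=r_j'w_j'-r_jw_j-\delta(\bar\alpha\cdot H_j).
\end{equation}
At such times define
\[
R_j=(\eps^2+r_j^2+r_j'^2)^{1/2},\qquad q_j=\frac{r_j+r_j'}{R_j^2},\qquad W=\sum_j\frac1{R_j}\ \ge\frac1C .
\]
The function $q_j$ replaces both $1/r_j$ and $1/r_j'$. Indeed $R_j^2(1-q_jr_j)=\eps^2+r_j'\,\delta r_j$, and similarly for $r_j'$, so that
\begin{equation}\label{qr}
|1-q_jr_j|+|1-q_jr_j'|\le C\,W\,(\eps+|\delta Z|).
\end{equation}
With $u=1+\sum_j|u_j|$ we have $|\dot r_j|+|\dot r_j'|\le C\hat u$, hence
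\begin{equation}\label{dq}
|q_j|\le\frac C{R_j},\qquad\Big|\frac d{dt}(a_jq_j)\Big|\le\frac{C\,\hat u}{R_j^2}.
\end{equation}
The functional is
\[
D=\eps+|P|+\sqrt\eta\;\Theta,\qquad P=\delta V-\sum_ja_j\,q_j\,\delta U_j,\qquad\Theta=W\,|\delta X|.
\]
By Lemma \ref{decomp}, for almost every $t$,
\begin{equation}\label{dV}
|\delta V|\le|P|+C\,\hat m\,\Theta,\qquad\eps+|\delta Z|\le C\,(1+\hat m)\,D/\sqrt\eta .
\end{equation}
Finally put $k=\eta^{-1}m^2+\eta\,u^2$, so that
\begin{equation}\label{k}
\|k\|_{L^1({\cal O})}\le C\,\eta,\qquad\eta+m\le C\,k,\qquad\hat m\,(\hat m+\hat u)\le C\,\hat k,
\end{equation}
and
\[
\ell_\eps(y,v)=\frac{\ind_{\cal K}}{\sqrt\eta}\Big(h_\eps+\sum_j\frac k{\eps+|r_j|}\Big).
\]
Since $k$ does not depend on $v$, \eqref{log} gives
\begin{equation}\label{ell}
\|\ell_\eps\|_{L^1}\le C\,\sqrt\eta\;|\log\eps| .
\end{equation}

\subsection{Proof of Proposition \ref{nobranch}: The main bound}

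We write $a_-=\max(-a,0)$.

\begin{lemma}\label{diffineq}
Almost surely, for almost every time at which both curves are in ${\cal K}$,
\[
\frac d{dt}\log D\le C_\eta\,(1+\hat m)+C\,\hat\ell_\eps+\sum_j\Big(\frac{(r_j\dot r_j)_-}{\eps^2+r_j^2}+\frac{(r_j'\dot r_j')_-}{\eps^2+r_j'^2}\Big),
\]
where $C_\eta$ does not depend on $\eps$.
\end{lemma}

\noindent{\bf Proof.} Let $\bar F=\sum_ja_j\bar u_j$. By \eqref{dU},
\[
\begin{split}
\dot P=\delta\bar F&+\sum_j\Big(w_j'\,\delta a_j+a_j\big[(1-q_jr_j')\,w_j'-(1-q_jr_j)\,w_j\big]\Big)\\
&+\sum_ja_j\,q_j\,\delta(\bar\alpha\cdot H_j)-\sum_j\delta U_j\,\frac d{dt}(a_jq_j).
\end{split}
\]
We have $|\delta\bar F|\le C_\eta|\delta Z|$. By \eqref{qr} the first sum is bounded by $CW\hat m\,(\eps+|\delta Z|)$. By Lemma \ref{decomp} and $R_j\ge\eps$, the second is bounded by $CW\hat m\,|\delta V|+C(\eps+\Theta)\,\hat h_\eps$. By \eqref{dq} the third is bounded by $CW\hat m\,\hat u\,\Theta$. Using \eqref{dV} and \eqref{k},
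\[
|\dot P|\le D\,\Big(C_\eta(1+\hat m)+\frac C{\sqrt\eta}\,(W\hat k+\hat h_\eps)\Big).
\]
Next $\dot\Theta\le CW|\delta V|+\Theta\sum_j(\dot R_j/R_j)_-$, so that by \eqref{dV}
\[
\sqrt\eta\;\dot\Theta\le D\,\Big(C\,W\,(\sqrt\eta+\hat m)+\sum_j(\dot R_j/R_j)_-\Big),
\]
and $\sqrt\eta+\hat m\le C\hat k/\sqrt\eta$. Since $2R_j$ is larger than both $\eps+|r_j|$ and $\eps+|r_j'|$, we have $W\hat k+\hat h_\eps\le2\sqrt\eta\,\hat\ell_\eps$. It remains to note that $\dot R_j/R_j=(r_j\dot r_j+r_j'\dot r_j')/R_j^2$.\cqfd

The last term in Lemma \ref{diffineq} contributes about $|\log\eps|$ each time a trajectory reaches a resonance. It cannot be controlled on the whole of $I$, but we only need it just after $t_0$.

\begin{lemma}\label{leaving}
Almost surely, for every $t_0<\max I$ with $(t_0,Z(t_0))\in{\cal K}$, there are $t_1>t_0$ and $C'<\infty$, depending on the trajectory, $t_0$ and $\eta$ but not on $\eps$, such that for every $j$
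\[
\int_{t_0}^{t_1}\frac{(r_j\dot r_j)_-}{\eps^2+r_j^2}\,dt\le C'+C\int_I\ell_\eps\,dt .
\]
\end{lemma}

\noindent{\bf Proof.} There are finitely many $j$, so we may fix one and drop the index. Take $t_1$ so that the curve stays in ${\cal K}$. If $r(t_0)\ne0$, we arrange that $r$ does not vanish on $[t_0,t_1]$, and the integral is bounded uniformly in $\eps$.

Assume that $r(t_0)=0$. We have $|\dot r-G(t,Z)|\le Cm$ with the continuous function $G=\bar\alpha\cdot\nabla_yr+\bar F\cdot\nabla_vr$. Let $G_0=G(t_0,Z(t_0))$. For $t_1$ close to $t_0$,
\[
|\dot r-G_0|\le\eta+C\,m\le C\,k\qquad\mbox{on }[t_0,t_1].
\]
Changing $r$ into $-r$ if necessary, assume that $G_0\ge0$. Then
\[
(r\dot r)_-\le G_0\,r_-+C\,k\,|r|\le r_-\,\dot r+C\,k\,|r| .
\]
The second term gives at most $C\int\ell_\eps$. For the first, $r(t_0)=0$ implies
\[
\int_{t_0}^{t_1}\frac{r_-\,\dot r}{\eps^2+r^2}\,dt=-\frac12\log\Big(1+\frac{r_-(t_1)^2}{\eps^2}\Big)\le0 .
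\]
This proves the lemma.\cqfd

\subsection{Conclusion of the proof of Proposition \ref{nobranch}}

Fix $\eta$ and a pair in ${\cal S}$, outside a null set. Choose $t_1$ as in Lemma \ref{leaving} for both curves. We have $D(t_0)=\eps$. On the other hand $\max_{[t_0,t_1]}D$ is bounded from below uniformly in $\eps$. Indeed $D\ge\sqrt\eta\,|\delta X|/C$, and if $\delta X$ vanishes on the whole interval then $P=\delta V$ does not. Integrating the inequality of Lemma \ref{diffineq}, we get
\[
1\le C\,\liminf_{\eps\to0}\frac1{|\log\eps|}\int_I\hat\ell_\eps\,dt\qquad\mbox{almost surely on }{\cal S}.
\]
The right-hand side no longer involves $t_0$ or $t_1$. Fatou's lemma, the bound on the laws of $Z(t)$, $Z'(t)$ and \eqref{ell} give $\pi({\cal S})\le C\sqrt\eta$. As $\eta$ is arbitrary, $\pi({\cal S})=0$.\cqfd

\subsection{Conclusion of the proof of Theorem \ref{thlin}}

\subsubsection{The flow}

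We follow the usual construction \cite{Am,AC}. Mollify the $u_j$ and let $\Phi_\nu(t,z)$ be the corresponding smooth flows, which preserve Lebesgue measure. For $z$ in a ball they are uniformly bounded on $[0,T]$, and so is $\int\!\!\int|\dot\Phi_\nu|^2\,dt\,dz$. The joint laws of $(\Phi_\nu,\Phi_{\nu'})$ are therefore tight on pairs of continuous curves. Approximating $F$ in $L^1$ by continuous fields, one sees that any limit as $\nu,\nu'\to\infty$ is a pair of regular random trajectories with the same initial point. By Proposition \ref{nobranch} they coincide.

Thus $\Phi_\nu$ converges locally in measure, uniformly on $[0,T]$, to a map $\Phi$ such that $\Phi(\cdot,z)$ is a trajectory for almost every $z$. The same argument backward in time gives the convergence of the inverses to a map $Y(t,z)$. For each $t$, the maps $\Phi(t,\cdot)$ and $Y(t,\cdot)$ preserve Lebesgue measure and are inverse to each other almost everywhere.

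\subsubsection{The solution is transported by the flow}

We claim that for every $T$ and almost every $z$
\begin{equation}\label{lagr}
g(T,\Phi(T,z))=g^0(z)+\int_0^TS(t,\Phi(t,z))\,dt,
\end{equation}
where $g$ is taken weakly continuous in time. We use the superposition principle \cite[Theorem 3.4]{AC}. It states that a narrowly continuous family $\mu_t$ of finite nonnegative measures, solving a continuity equation with a velocity in $L^1(\mu_t\,dt)$, is the family of time marginals of a measure on integral curves.

To include the source, in the spirit of \cite{Sm}, we add a variable $\zeta\in\R$. Set $S=0$ outside $(0,T)$ and
\[
\mu_t=g(t,z)\,dz\otimes\delta_{\zeta=0}+\big(S_+(t-\zeta,z)\,\ind_{\zeta<0}+S_-(t-\zeta,z)\,\ind_{\zeta>0}\big)\,dz\,d\zeta .
\]
This solves the continuity equation with velocity $(\alpha,F,0)$ on $\{\zeta=0\}$ and $(0,0,1)$ elsewhere. Each curve given by the superposition principle lies in $\{\zeta=0\}$ during an interval $[t_-,t_+]$. Its component $Z$ is a trajectory there, and is constant before and after. From $\mu_0$ and $\mu_T$ we read that $(t_-,Z(t_-))$ and $(t_+,Z(t_+))$ have the laws
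\begin{equation}\label{laws}
\delta_0\otimes g^0\,dz+S_+\,dt\,dz\qquad\mbox{and}\qquad\delta_T\otimes g(T)\,dz+S_-\,dt\,dz .
\end{equation}
Hence $l_\pm=Y(t_\pm,Z(t_\pm))$ have absolutely continuous laws, and $\Phi(t_\pm,l_\pm)=Z(t_\pm)$ almost surely.

Let us check that $l_-=l_+$ almost surely. This is clear if $t_-=t_+$. For rationals $s<s'$, restrict to the event $t_-\le s<s'\le t_+$. There $Z$ and $\Phi(\cdot,Y(s,Z(s)))$ are regular random trajectories on $[s,s']$, so they coincide by Proposition \ref{nobranch}, and $Y(s',Z(s'))=Y(s,Z(s))$. By continuity, on $\{t_-<t_+\}$ we have $Z=\Phi(\cdot,l)$ on $[t_-,t_+]$, for some $l$ with absolutely continuous law. The curve $\Phi(\cdot,l)$ meets $\Phi(\cdot,l_\pm)$ at time $t_\pm$. We exhaust the space by events on which $l$ and $l_\pm$ have bounded densities, and Proposition \ref{nobranch} gives $l=l_\pm$.

The two measures \eqref{laws} thus have the same image under $Y$, which is \eqref{lagr}. For a test function $\varphi$ we now differentiate $(\beta(g)\,\varphi)(t,\Phi(t,z))$ in $t$ and integrate in $t$ and $z$. This gives the equation for $\beta(g)$ with its initial value.

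For the last assertion of the theorem, apply this with $\beta(g)=g^2$ to the difference of two solutions, and test against $e^{-Ct}(1+|z|^2)^{-n-d}$ with $C$ large.\cqfd

\section{Proof of Theorem \ref{thvmb}}

Once Theorem \ref{thlin} is available, the scheme is that of \cite{DL1,Li}. We write $\jv=1+|v|$, $F=\pm(E+v\times B)$, and ${\cal L}$ for the corresponding transport operator.

\subsection{The approximate system}

Let $\varrho_\nu$ be radial mollifiers in $x$, and
\[
f^0_\nu=\min(f^0,\nu)\,\ind_{|x|^2+|v|^2\le\nu}+\nu^{-1}e^{-|x|^2-|v|^2}.
\]
These data converge to $f^0$ in $L^1$, together with their moments and entropy. Define $Q_\nu$ and ${\cal D}_\nu$ by replacing $b$ with $b\,w_\nu$, where
\[
w_\nu=\frac{\ind_{|v|^2+|v_*|^2\le\nu}}{1+(f+f_*+f'+f'_*)/\nu}.
\]
This weight has all the symmetries of a collision. On nonnegative functions, $Q_\nu$ is globally Lipschitz in $L^1$ and in $L^\infty$, and $Q_\nu(f)\ge-C_\nu f$. We solve \eqref{vmb} on $[0,\nu]$ with data $(f^0_\nu,E^0,B^0)$, collision term $Q_\nu$, force $\varrho_\nu*F$ and current $\varrho_\nu*j$.

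To do so, take a symmetric current $J\in C([0,\nu],L^2)$ and solve Maxwell's equations. The mollified force has a smooth measure preserving flow, along which Picard iteration gives a unique $f$. It is symmetric, bounded, and bounded from below by a Gaussian. Its mass is constant, and the balance of kinetic energy gives
\[
\|\varrho_\nu*j(t)\|_{L^2}\le C_\nu\Big(1+\int_0^t\|J\|_{L^2}\Big).
\]
So $J\mapsto\varrho_\nu*j$ preserves the convex set $\{\|J(t)\|_{L^2}\le C_\nu e^{C_\nu t}\}$. This map is continuous, by the continuous dependence of the flow and Gronwall's lemma in $L^1$. Its image is bounded in $H^1$, tight by the moment in $x$, and equi-Lipschitz in time by the equation for $j$. Schauder's theorem gives a solution $(f_\nu,E_\nu,B_\nu)$.

This solution conserves mass and total energy and satisfies the entropy identity. In the usual way, \eqref{bounds} and $\int_0^T\!\int{\cal D}_\nu$ are bounded on each $[0,T]$ uniformly in $\nu$. Along a subsequence, $f_\nu\rightharpoonup f$ weakly in $L^1$ and $(E_\nu,B_\nu)\rightharpoonup(E,B)$ weakly in $L^2$ on each $[0,T]$. The limit is symmetric. It satisfies the bound on \eqref{bounds}, Maxwell's equations, the local conservation of mass and the energy inequality.

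\subsection{The limit field is a sum of waves}

Extend $(E,B)$ to $t<0$ by solving Maxwell's equations with $j=0$. In plane symmetry let $s=x$ and $O=\R$, and use Cartesian components. In cylindrical symmetry let $s=|x|$ and $O=\R^2\setminus\{0\}$, and number the radial, angular and axial components by $1,2,3$. The components depend only on $(t,s)$. By Maxwell's equations, each of
\[
\partial_tE_1,\qquad\partial_tB_1,\qquad(\partial_t\pm\partial_s)(E_2\pm B_3),\qquad(\partial_t\pm\partial_s)(E_3\mp B_2)
\]
is a combination of components of $j$ and, in the cylindrical case, of $E_2/s$ and $B_2/s$. The six functions $E_1$, $B_1$, $E_2\pm B_3$, $E_3\mp B_2$ therefore satisfy \eqref{wave} with $\lambda=\nabla_{t,x}(s-ct)$, $c\in\{0,1,-1\}$. So $F$ has the form \eqref{force}, and Theorem \ref{thlin} applies on $O$, with $\alpha$ the projection on the first one or two components of $v$.

In the cylindrical case its conclusion extends across the axis. Indeed $\beta(g)$ is locally bounded, and a cut-off at distance $\rho$ from the axis has a gradient of size $O(\rho)$ in $L^1(\R^2)$.

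\subsection{Passing to the limit}

We extract subsequences without further mention.

\subsubsection{The truncated equations}

Let $\tau_k(s)=ks/(k+s)$, so that $0\le\tau_k'\le1$ and $s\,\tau_k'\le\tau_k\le k$. With $m_\nu=\int\jv f_\nu\,dv$, we have for every $A>1$
\begin{equation}\label{gainloss}
Q^-_\nu\le C\,\jv\,f_\nu\,m_\nu,\qquad Q^+_\nu\le A\,Q^-_\nu+\frac{{\cal D}_\nu}{\log A}.
\end{equation}
By \eqref{bounds} the $m_\nu$ are equi-integrable, hence so is $\tau_k'(f_\nu)\,Q_\nu$ on compact sets. We may assume that, for each integer $k$,
\[
\tau_k(f_\nu)\rightharpoonup g_k\ \mbox{ weakly-$*$ in }L^\infty,\qquad\tau_k'(f_\nu)\,Q_\nu\rightharpoonup S_k\ \mbox{ weakly in }L^1_{loc}.
\]
Also by \eqref{bounds}, on bounded time intervals,
\begin{equation}\label{tails}
\sup_\nu\|\jv\,(f_\nu-\tau_k(f_\nu))\|_{L^1}\longrightarrow0\quad\mbox{as }k\to\infty .
\end{equation}
In particular $g_k$ increases to $f$.

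We use the averaging lemma of \cite{DLM} in the following form. Let $1<q\le2$, let $h_\nu$ and $G_\nu$ be bounded in $L^q$ with the $h_\nu$ supported in a fixed compact set, and let
\[
(\partial_t+v\cdot\nabla_x)\,h_\nu=(1-\Delta_{t,x})^{1/4}(1-\Delta_v)\,G_\nu .
\]
Then $\int h_\nu\psi(v)\,dv$ is relatively compact in $L^q$ for every $\psi\in C_c^\infty$. For a localization of $\tau_k(f_\nu)$ the right-hand side is bounded in $L^1+\dv_vL^1$, so it has this form for $q$ close to $1$.

The averages of $\tau_k(f_\nu)$ are bounded, and so they converge strongly in $L^2_{loc}$. We can then pass to the limit in the force term and get
\begin{equation}\label{gk}
{\cal L}g_k=S_k,\qquad g_k(0)=\tau_k(f^0).
\end{equation}
By \eqref{tails} and \eqref{bounds}, $\int f_\nu\psi\,dv\to\int f\psi\,dv$ in $L^1$ whenever $|\psi(v)|\le C\jv$. In particular $m_\nu\to m=\int\jv f\,dv$ in $L^1$ and almost everywhere.

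\subsubsection{The collision term}

The sets $K_A=\{(t,x):\ t+|x|\le A,\ \sup_\nu m_\nu\le A\}$ increase to a set of full measure. We have
\[
\int_{K_A}\int\!\!\int f_\nu f_{\nu*}\,\big(1+|v|^2+|v_*|^2+\log_+(f_\nu f_{\nu*})\big)\le C_A .
\]
So $(1+|v|+|v_*|)\,f_\nu f_{\nu*}$ is weakly compact in $L^1(K_A\times\R^6)$. Testing against products $\psi(v)\,\psi_*(v_*)$ shows that the limit of $f_\nu f_{\nu*}$ is $ff_*$.

Now $0\le w_\nu\le1$ and $w_\nu\to1$ locally in measure. Therefore $b\,w_\nu f_\nu f_{\nu*}\rightharpoonup b\,ff_*$ in $L^1(K_A\times\R^6\times S^2)$. The same holds for the primed products, by the change of variables $(v,v_*)\mapsto(v',v_*')$. As in \cite{DL4}, this gives the entropy inequality, since $(a,a')\mapsto(a'-a)\log(a'/a)$ is convex and homogeneous of degree one. The bounds \eqref{gainloss} for $f$ then show that $Q^\pm/(1+f)\in L^1_{loc}$.

It also follows that $Q_\nu\rightharpoonup Q(f)$ weakly in $L^1(K_A\times\R^3)$, so that $Q_\nu$ is equi-integrable there. As $k\to\infty$, $\tau_k'(f_\nu)\to1$ locally in measure, uniformly in $\nu$. Hence $S_k\to Q(f)$ in $L^1(K_A\times\{|v|\le A\})$ for each $A$, and
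\begin{equation}\label{inmeasure}
S_k\longrightarrow Q(f)\quad\mbox{locally in measure.}
\end{equation}

Finally, \eqref{gainloss} gives $|\tau_k'(f_\nu)\,Q_\nu|\le C\jv\,\tau_k(f_\nu)\,m_\nu+C\,{\cal D}_\nu$. We pass to the limit in the sense of measures. Since $S_k$ is a function, only the absolutely continuous part $\bar{\cal D}\in L^1_{loc}$ of the limit of ${\cal D}_\nu$ matters, and
\begin{equation}\label{dom}
|S_k|\le C\,\jv\,g_k\,m+C\,\bar{\cal D}.
\end{equation}

\subsection{Conclusion of the proof of Theorem \ref{thvmb}}

Let $(1+s)\,\beta'(s)$ be bounded. Theorem \ref{thlin} applied to \eqref{gk} gives
\[
{\cal L}\beta(g_k)=\beta'(g_k)\,S_k,\qquad\beta(g_k)(0)=\beta(\tau_k(f^0)).
\]
As $|\beta(g_k)|\le C+C\log(1+f)$, we have $\beta(g_k)\to\beta(f)$ in $L^2_{loc}$, and the initial values converge as well. By \eqref{dom} the right-hand side is dominated by $C(\jv\,m+\bar{\cal D})\in L^1_{loc}$. By \eqref{inmeasure} it converges to $\beta'(f)\,Q(f)$ in $L^1_{loc}$. This is \eqref{renorm}.\cqfd

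\section{Proof of Theorem \ref{thcounter}}

A particle accelerated through the resonance with a wave of amplitude $a$ and frequency $k$ receives a kick of size $a\,k^{-1/2}$. The kick depends on its position at the much finer scale $1/k$. This scattering is classical, see \cite{Ne}. We arrange infinitely many resonances so that each kick determines the phase at the next, coarser one. Cascades of scales are also behind the counterexamples for first order equations, see for instance \cite{De,CHR}.

\subsection{Definition of the force and reduction of the problem}

We may assume that $1/4<s<1/2$. Fix $1<\gamma<(s+1/2)^{-1}$ and put
\[
k_n=e^{\gamma^n},\qquad\kappa_n=k_n^{-s-1/2},\qquad\Lambda_n=k_n\kappa_n,\qquad\xi_{n-1}=\frac{8^n}{k_{n-1}\,\kappa_n}=8^n\,k_n^{-\sigma},
\]
where $\sigma=1/\gamma-s-1/2\in(0,1/4)$. In this section the positive constants $C,c$ depend only on $s$ and $\gamma$. We write $o_n$ for any quantity bounded by $Ck_n^{-c}$; note that $9^no_n=o_n$. The integer $n_0$ is taken large in terms of $s$ and $\gamma$. In particular $k_{n+1}\ge2k_n$ and $\xi_{n+1}\le\xi_n/2\le1/2$ for $n\ge n_0$. Define
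\[
F(t,x)=1+\sum_{l\ge n_0}2^{-l}\sum_{m\ge n_0}k_m^{-s}\cos\big(k_m(x-\xi_lt)\big).
\]
After shifting the index $l$, this is \eqref{infinite} with $F^0(x)=1+2^{1-n_0}\sum_{m\geq n_0}k_m^{-s}\cos(k_mx)$. The series is lacunary, so $F^0$ is bounded and $C^s$.

For $N>n_0$ and $\vartheta\in[0,2\pi]$, we truncate $F$ and shift the phase of its finest mode:
\[
F^{N,\vartheta}=1+\sum_{m=n_0}^NF^\vartheta_m,\qquad F_m^\vartheta=k_m^{-s}\sum_{l=n_0}^N2^{-l}\cos\big(k_m(x-\xi_lt)+\vartheta\,\ind_{m=N}\big).
\]
These forces take values in $[1/2,2]$, are bounded in $C^s$, and converge to $F$ uniformly in $(t,x,\vartheta)$. Let $Z^\vartheta=(X^\vartheta,V^\vartheta)$ be the trajectory of $F^{N,\vartheta}$ starting from $(x,v)$. Put $\delta X=X^\vartheta-X^0$ and $\delta V=V^\vartheta-V^0$.

\begin{prop}\label{spread}
For all $N>n_0$, $x\in\R$ and $v\in[-2,-1]$,
\[
\frac1{2\pi}\int_0^{2\pi}\sup_{t\le7}|\delta X(t)|\,d\vartheta\ge\frac1{2\,k_{n_0}} .
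\]
\end{prop}

This implies the theorem. Take $(x,v,\vartheta)$ uniformly distributed in $[0,1]\times[-2,-1]\times[0,2\pi]$. The pairs $(Z^0,Z^\vartheta)$ are locally equi-Lipschitz, so their laws converge along a subsequence $N\to\infty$. The limit is a pair $(Z,Z')$ of random trajectories of $F$ with $Z(0)=Z'(0)$. The laws of $Z(t)$ and $Z'(t)$ have densities at most $1$.

By Proposition \ref{spread}, $Z\ne Z'$ with positive probability. So there are a time $T$ and disjoint balls $B,B'$ such that $\{Z(T)\in B,\ Z'(T)\in B'\}$ has positive probability. Restricted to this event, the laws of $Z(t)$ and $Z'(t)$ are two bounded nonnegative integrable solutions. They agree at time $0$ and differ at time $T$.

\subsection{Proof of Proposition \ref{spread}: First steps}

\subsubsection{Oscillatory integrals}

Let $1/2\le\ddot\phi\le2$ on an interval $I$. By van der Corput's lemma \cite{St},
\begin{equation}\label{vdc}
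\Big|\int_Ie^{ik\phi}\,dt\Big|\le\frac C{k^{1/2}+k\,\min_I|\dot\phi|}.
\end{equation}
Assume in addition that $\ddot\phi$ is bounded in $C^s$, that $\dot\phi(t_*)=0$, and that $I$ contains $[t_*-h,t_*+h]$ with $h=k^{-1/2+s/10}$. Then
\begin{equation}\label{stat}
\int_Ie^{ik\phi}\,dt=\Big(\frac{2\pi}{k\,\ddot\phi(t_*)}\Big)^{1/2}e^{ik\phi(t_*)+i\pi/4}+O(k^{-1/2-s/10}).
\end{equation}
Indeed, replacing $\phi$ by its quadratic Taylor polynomial for $|t-t_*|\le h$ costs $Ckh^{3+s}$. The remaining parts of this integral and of the Fresnel integral are $O(1/(kh))$ by \eqref{vdc}.

For $n_0\le n\le N$ we separate the modes $m\ge n$ from the others and write
\begin{equation}\label{split}
\delta V(t)=e_n(t)+\int_0^tq_n\,\delta X\,dt',
\end{equation}
with
\[
e_n(t)=\sum_{m\ge n}\int_0^t\big(F^\vartheta_m(t',X^\vartheta)-F^0_m(t',X^0)\big)\,dt',\qquad q_n=\sum_{m<n}\int_0^1\partial_xF_m^0(t,X^0+\rho\,\delta X)\,d\rho .
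\]
All the phases involved are of the form
\begin{equation}\label{phase}
\phi=X^0+\rho\,\delta X-\xi_l\,t,\qquad0\le\rho\le1,
\end{equation}
and satisfy $1/2\le\ddot\phi\le2$. By \eqref{vdc}, $|e_n|\le C\kappa_n$ and $|\int_Iq_n|\le C\Lambda_{n-1}$ for every interval $I$.

Let $D(t)=\int_0^t|\delta V|\ge|\delta X(t)|$. An integration by parts in \eqref{split} gives $|\delta V|\le C\kappa_n+C\Lambda_{n-1}D$. Since $\Lambda_{n-1}\,9^n/k_n=\kappa_n\,o_n$,
\begin{equation}\label{sup}
D(t)\le9^n/k_n\quad\Longrightarrow\quad|\delta V|\le C\,\kappa_n\ \mbox{ on }[0,t].
\end{equation}

\subsubsection{Between two resonances}

For $n_0\le l\le N$ define $t_l\in[1/2,6]$ by $V^0(t_l)=\xi_l$, and put $t_{N+1}=0$. These times do not depend on $\vartheta$, and $t_N<\dots<t_{n_0}$. Let $J_n=[t_n,t_{n-1}]$. For $n_0<n\le N$ we have $\xi_{n-1}/4\le|J_n|\le2\,\xi_{n-1}$.

\begin{lemma}\label{confine}
One has $k_ND(t_N)=o_N$, and $D(t_n)\le9^n/k_n$ for $n_0\le n\le N$. Moreover, for $n_0<n\le N$,
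\begin{equation}\label{L1}
\int_{J_n}|\delta V-e_n|\,dt=|J_n|\,\kappa_n\,o_n .
\end{equation}
\end{lemma}

\noindent{\bf Proof.} We argue by decreasing induction on $n$, starting from $n=N+1$ where $D(t_n)=0$. Let $J$ be the largest initial subinterval of $J_n$ on which $D\le9^{n-1}/k_{n-1}$. By \eqref{sup}, $|\delta V|\le k_{n-1}^{-1/2}$ on $J$.

The function $\Delta(t)=\min_{n_0\le l\le N}|t-t_l|$ is concave on $J$. Let $\bar t$ be its maximum point there; if $n=N+1$ then $\bar t=0$. For $m\le n-1$, the phases \eqref{phase} satisfy $|\dot\phi|\ge\Delta/2-k_m^{-1/2}$ on $J$. So by \eqref{vdc}
\begin{equation}\label{L2}
\Big\|\int_{\bar t}^te^{ik_m\phi}\Big\|_{L^2(J)}\le\Big\|\frac C{k_m^{1/2}+k_m\Delta}\Big\|_{L^2(J)}\le C\,k_m^{-3/4}.
\end{equation}
Let $n'=\min(n,N)$ and $G(t)=\int_{\bar t}^tq_{n'}$. As $s>1/4$, \eqref{L2} gives $\|G\|_{L^2(J)}\le Ck_{n_0}^{1/4-s}\le1/10$. Integrating by parts in \eqref{split}, we have on $J$
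\[
\delta V(t)-e_{n'}(t)=O\big(\Lambda_{n'-1}\,D(t_n)\big)+\int_{t_n}^t(G(t)-G(t'))\,\delta V(t')\,dt' .
\]
Therefore
\begin{equation}\label{absorb}
\|\delta V-e_{n'}\|_{L^2(J)}\le|J|^{1/2}\Big(C\,\Lambda_{n'-1}\,D(t_n)+\frac15\,\|\delta V\|_{L^2(J)}\Big),
\end{equation}
and $|J|^{1/2}/5<1/2$.

If $n=N+1$, \eqref{L2} gives $\|e_N\|_{L^2(J)}\le Ck_N^{-s-3/4}$. By \eqref{absorb}, $D\le Ck_N^{-s-3/4}=o_N/k_N$ on $J$.

If $n\le N$, the induction hypothesis gives $\Lambda_{n-1}D(t_n)=\kappa_no_n$. By \eqref{absorb}, $\|\delta V\|_{L^2(J)}\le C|J|^{1/2}\kappa_n$, and on $J$
\[
D\le\frac{9^n}{k_n}+C\,\xi_{n-1}\,\kappa_n=\frac{9^n}{k_n}+\frac{C\,8^n}{k_{n-1}} .
\]
In both cases $D<9^{n-1}/k_{n-1}$ on $J$, so that $J=J_n$. This closes the induction. Finally \eqref{L1} follows from \eqref{absorb} and $|J_n|^{1/2}=o_n$.\cqfd

\subsection{Proof of Proposition \ref{spread}: The recursion on the phases}

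Put $\theta_N=\vartheta$, and $\theta_n=k_n\,\delta X(t_n)$ for $n_0\le n<N$.

\begin{lemma}\label{recursion}
For $n_0<n\le N$ there are $A_n\in[4^{n-1},4^{n+2}]$ and $c_n\in\R$, independent of $\vartheta$, such that
\[
\theta_{n-1}=T_n(\theta_n)+o_n,\qquad T_n(\theta)=A_n\big(\cos(\theta+c_n)-\cos c_n\big).
\]
\end{lemma}

\noindent{\bf Proof.} Let $h=k_n^{-1/2+s/10}$. We compute $e_n(t)$ for $t\in J_n$ at distance at least $2h$ from the endpoints. The modes $m>n$ contribute $O(\kappa_{n+1})=\kappa_no_n$. For the mode $n$ we consider each speed $\xi_l$.

{\em The speeds not yet reached, $l<n$.} Since $(s+1/2)/\gamma>(s+1/2)^2>1/2$, Lemma \ref{confine} and \eqref{sup} give $|\delta V|\le C\kappa_{n-1}\le h/2$ on $[0,t]$. Both velocities therefore stay below $\xi_l-h/2$ on $[0,t]$. By \eqref{vdc} these terms contribute $\kappa_no_n$.

{\em The speeds already crossed, $l\ge n$.} Here $|\delta V(t_l)|\le C\kappa_n$. So the phase $X^\vartheta-\xi_lt$ is stationary at a time $t_l+O(\kappa_n)$. At that time its value is
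\[
X^0(t_l)-\xi_l\,t_l+\delta X(t_l)+O(\kappa_n^2),
\]
and $k_n\kappa_n^2=o_n$. Its second derivative is $\ddot X^0(t_l)+o_n$, by the H\"older bound and $|F^{N,\vartheta}-F^{N,0}|\le2k_N^{-s}$. We apply \eqref{stat} to both trajectories. For $l>n$ we have $k_n|\delta X(t_l)|\le k_n9^{n+1}/k_{n+1}=o_n$, and the two main terms cancel. Only $l=n$ is left:
\[
e_n(t)=\kappa_n\,2^{-n}\Big(\frac{2\pi}{\ddot X^0(t_n)}\Big)^{1/2}\big(\cos(\theta_n+c_n)-\cos c_n\big)+\kappa_n\,o_n,
\]
with $c_n=k_n(X^0(t_n)-\xi_nt_n)+\pi/4$. For $n=N$ we have used $k_N\,\delta X(t_N)=o_N$.

The excluded part of $J_n$ has length $4h=|J_n|\,o_n$, and $|e_n|\le C\kappa_n$ there. Now
\[
\theta_{n-1}=k_{n-1}\,\delta X(t_n)+k_{n-1}\int_{J_n}\delta V\,dt,
\]
and the first term is $o_n$. Since $8^n/4\le k_{n-1}|J_n|\,\kappa_n\le2\cdot8^n$, the lemma follows from \eqref{L1}, with $A_n=k_{n-1}|J_n|\,\kappa_n\,2^{-n}(2\pi/\ddot X^0(t_n))^{1/2}$.\cqfd

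\subsection{Conclusion of the proof of Proposition \ref{spread}}

Let $\bar\theta=T_{n_0+1}\circ\dots\circ T_N(\vartheta)$. As $T_n$ is $A_n$-Lipschitz, Lemma \ref{recursion} gives, for $n_0$ large,
\[
|\theta_{n_0}-\bar\theta|\le C\sum_{n>n_0}4^{(n+2)^2}\,k_n^{-c}\le\frac14 .
\]

The image of the uniform law on $[0,2\pi]$ under $T_n$ is a translate of the law with density $\pi^{-1}(A_n^2-\theta^2)^{-1/2}\,\ind_{|\theta|<A_n}$. A translation by at most $2\pi$ changes this density by at most $CA_n^{-1/2}$ in $L^1$. Averaging over these translations, we see that modulo $2\pi$ the image is within $C\,2^{-n}$ of the uniform law in total variation.

Each $T_n$ is periodic, and taking images does not increase the total variation. So the law of $\bar\theta$ modulo $2\pi$ is within $C\sum_{n>n_0}2^{-n}\le1/4$ of the uniform law. Hence the average of $e^{i\theta_{n_0}}$ over $\vartheta$ has modulus at most $1/2$, and
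\[
\frac{k_{n_0}}{2\pi}\int_0^{2\pi}|\delta X(t_{n_0})|\,d\vartheta\ge\frac1{2\pi}\int_0^{2\pi}|1-e^{i\theta_{n_0}}|\,d\vartheta\ge\frac12 .
\]
This proves Proposition \ref{spread} and Theorem \ref{thcounter}.\cqfd

\end{document}
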